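\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=cyan]{hyperref}

\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{theoremx}{Theorem}
\renewcommand\thetheoremx{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\TT{\mathbf T}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cW{\mathcal W}
\newcommand\cZ{\mathcal Z}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fm{\mathfrak m}
\newcommand\fn{\mathfrak n}
\newcommand\fs{\mathfrak s}
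\newcommand\aff{\mathrm{aff}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\wh{\widehat}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\len{len}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\vol{vol}

\title[Formal Degree of Discrete Series]{Formal Degree of Discrete Series with Non-singular Support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schwein and Ohara proved the formal degree conjecture of Hiraga, Ichino, and Ikeda for the regular and the non-singular supercuspidals of a tame $p$-adic group. We prove it for every discrete series representation whose supercuspidal support is non-singular, in any depth and on any inner form, when $p$ is odd and prime to the order of the Weyl group. The proof consists of two reductions, neither of which requires non-singularity. The first passes to depth zero. The second passes from a discrete series to its supercuspidal support, for any correspondence that gives the expected Jacquet modules.
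\end{abstract}

\maketitle

Let $G$ be a reductive group over a nonarchimedean local field~$k$ whose residue field has order~$q$ and characteristic~$p$. Each discrete series representation $\pi$ of $G(k)$ has a formal degree $\deg\pi$, which takes the place of its dimension. If $\pi$ is compactly induced, as all known supercuspidals are, then $\deg\pi$ is a dimension divided by a volume. The other discrete series are subquotients of parabolic inductions, and their formal degrees are harder to reach.

Assume that $G$ splits over a tame extension and that $p$ is odd and prime to the order of the absolute Weyl group. By work of Kim and Yu \cite{KY} and Fintzen \cite{Fin}, every Bernstein block of $G(k)$ then has a type built from twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$, generic characters of depths $r_0<\dots<r_{d-1}$, and a depth-zero type for~$G^0$. Adler, Fintzen, Mishra, and Ohara \cite{AFMO2} showed that the two types have the same Hecke algebra. So an irreducible representation $\pi$ of $G(k)$ has a \emph{reduction} $\pi^0$, a depth-zero representation of $G^0(k)$. Let $R_i$ be the absolute root system of~$G^i$, write $\exp_q(t)=q^t$, and use the Gross--Gan measure of a level-zero additive character~$\psi$.

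\begin{theoremx}\label{thmA}
If $\pi$ is a discrete series representation then so is $\pi^0$, and
\[
\deg\pi=\deg\pi^0\cdot\exp_q\Bigl(\tfrac12\sum_{i=0}^{d-1}(1+r_i)(|R_{i+1}|-|R_i|)\Bigr).
\]
\end{theoremx}

For supercuspidal $\pi$ this is Schwein's formula \cite[Theorem~A]{Sch}. That the two Plancherel measures are proportional goes back to \cite{AFMO2}; we evaluate the constant with Schwein's length computation.

The main subject of the paper is the arithmetic meaning of $\deg\pi$. Let $A$ be the maximal split central torus of~$G$. For a discrete $L$-parameter $\varphi$ with enhancement~$\rho$, let $S_\varphi^\natural$ be the centralizer of $\varphi$ in the dual group of $G/A$, and put
\[
\Delta(\varphi,\rho)=\frac{\dim\rho}{|S_\varphi^\natural|}\,|\gamma(0,\varphi,\Ad,\psi)|,
\]
where $\Ad$ is the adjoint representation on $\wh\fg/\Lie Z(\wh G)^{\Gamma_k}$.

\begin{conjecture}[Hiraga--Ichino--Ikeda \cite{HII}]\label{conj}
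If the discrete series $\pi$ has enhanced parameter $(\varphi,\rho)$ then $\deg\pi=\Delta(\varphi,\rho)$.
\end{conjecture}

The conjecture has been established for several families of groups, among them classical groups \cite{ILM,BP} and $\mathrm G_2$ \cite{Tak}. For general groups, progress has come one class of representations at a time. Schwein \cite{Sch} treated Kaletha's regular supercuspidals \cite{Kal1}, and Ohara \cite{Oha1} the non-singular ones \cite{Kal2}. Fujii \cite{Fuj} treated the depth-zero supercuspidals of many simple adjoint groups. Beyond supercuspidals, Feng, Opdam, and Solleveld \cite{FOS} treated unipotent representations, and Ricci \cite{Ric} the principal series of quasi-split groups.

We say that $\pi$ has \emph{non-singular support} if the supercuspidal support of $\pi^0$ is non-singular in the sense of \cite{SX}. This class contains the non-singular supercuspidals, the principal series of quasi-split groups, and all the blocks supported on a regular supercuspidal of a Levi subgroup. Solleveld and Xu \cite{SX} constructed its Langlands correspondence in depth zero, and Mishra \cite{Mis2} lifted their correspondence to positive depth.

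\begin{theoremx}\label{thmB}
Conjecture~\ref{conj} holds for every discrete series representation with non-singular support, whatever choices are made in constructing the correspondence.
\end{theoremx}

We deduce this from Ohara's theorem in depth zero and the following result, which applies to all blocks. Its hypothesis, Definition~\ref{def:compat}, asks that Jacquet modules be given by the geometry of the parameters in the way prescribed by Aubert, Moussaoui, and Solleveld.

\begin{theoremx}\label{thmC}
Let $\pi$ be a discrete series representation, and let $\sigma$ be the supercuspidal support of $\pi^0$, twisted to be unitary. Suppose that the block of $\pi^0$ has a Langlands correspondence compatible with Jacquet modules. Let $(\varphi,\rho)$ be the lift to $G$ of the parameter of~$\pi^0$, and let $(\varphi_\sigma,\epsilon)$ be the parameter of~$\sigma$. Then
\[
\frac{\deg\pi}{\Delta(\varphi,\rho)}=\frac{\deg\sigma}{\Delta(\varphi_\sigma,\epsilon)}.
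\]
\end{theoremx}

To prove Theorem~\ref{thmC} we compare $\pi^0$ with unipotent representations of an unramified group $H$, whose dual comes from the centralizer of inertia, and then apply \cite{FOS}. Comparisons of this kind appear in the work of Reeder \cite{Ree}, Ohara \cite{Oha2}, Fujii \cite{Fuj}, and Ricci \cite{Ric}. In a general block the Hecke algebra is twisted by a $2$-cocycle and the centralizer of inertia is disconnected, so the block need not be equivalent to one for~$H$. We avoid the need for an equivalence by dividing both sides of the conjecture by the length of a Jacquet module. After this division the cocycle disappears from the automorphic side (Lemma~\ref{lem:ratio}), and the disconnectedness disappears from the Galois side (Lemma~\ref{lem:kappa}). What remains can be read off from exponents (Lemma~\ref{lem:linear}).

We do not settle the conjecture for all blocks with singular support. Mishra \cite{Mis1} has constructed a correspondence for tame supercuspidals, but we know of no extension of it to all singular blocks. For any extension compatible with Jacquet modules, Theorem~\ref{thmC} leaves only the depth-zero supercuspidals to be checked.

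Sections~\ref{sec:not} and~\ref{sec:llc} set up notation and state the results that we quote. Section~\ref{sec:aut} treats the automorphic side, Section~\ref{sec:gal} treats the Galois side, and Section~\ref{sec:com} compares them.

\section{Notation}\label{sec:not}

\subsection{Groups}
The assumptions of the introduction on $G$ and $p$ remain in force. Write $\Gamma_k\supset W_k\supset I_k\supset P_k$ for the Galois, Weil, inertia, and wild inertia groups. Moy--Prasad subgroups and their quotients are written $G(k)_{x,r}$ and $\fg_{x,r:s}$, and $\len$ denotes length over the integers of~$k$. Both sides of Conjecture~\ref{conj} are unchanged by twisting, so discrete series are taken to have unitary central character.

Let $A_G=A$ and $\fa_G=X_*(A)\otimes\RR$. For a Levi subgroup $M$ we have $\fa_M=\fa\oplus\fa_G$, where $\fa$ is spanned by coroots. We view $X_*(A_M/A)$ as a lattice in $\fa\simeq\fa_M/\fa_G$. Each $\nu\in\fa^*$ defines a positive unramified character $\exp\nu$ of $M(k)$. For commensurable groups we put $[L:L']=[L:L\cap L']/[L':L\cap L']$.

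\subsection{Measures}
The Gross--Gan measure gives $G(k)_{x,0+}$ the volume $\exp_q(-\frac12\dim G-\frac12\len\fg_{x,0:0+})$; see \cite[\S3.8]{Sch}. Apply this to $G/A$ and use $|A(k)_{0:0+}|=(q-1)^{\dim A}$. For a compact open subgroup $K\supseteq A(k)_0$, the volume $\vol K$ of its image in $G(k)/A(k)$ is then
\begin{equation}\label{eq:vol}
\vol K=\frac{[K:G(k)_{x,0+}]}{(1-q^{-1})^{\dim A}}\exp_q\bigl(-\tfrac12\dim G-\tfrac12\len\fg_{x,0:0+}\bigr).
\end{equation}

\subsection{Parameters}
We regard $G$ as a rigid inner twist, which provides a finite central cover $\wh G^+\to\wh G$. A superscript $+$ denotes preimage in this cover. An enhancement of $\varphi$ is an irreducible representation of $\pi_0(S_\varphi^+)$, where $S_\varphi=Z_{\wh G}(\varphi)$. Arthur's convention, used in \cite{HII,AMS3,Sol}, alters these groups only by central subgroups. It changes neither $\dim\rho$ nor the modules of Section~\ref{sec:graded}. A parameter is \emph{tame} if $\varphi(w)=1\rtimes w$ for $w\in P_k$.

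Let $V$ be a self-dual representation of $W_k\times\SL_2(\CC)$ with $V^{I_k}=0$, all of whose ramification breaks equal $r\geq0$. Its $L$-factor is trivial, its root number has absolute value one, and its Artin conductor is $(1+r)\dim V$. Hence
\begin{equation}\label{eq:gamma}
|\gamma(0,V,\psi)|=\exp_q\bigl(\tfrac12(1+r)\dim V\bigr).
\end{equation}

\section{Langlands correspondence for Bernstein blocks}\label{sec:llc}

\subsection{Depth-zero types}\label{sec:types}
Let $\fs=[M,\sigma]$ be a depth-zero block. Let $\cO$ be the set of unramified twists of~$\sigma$, and $W_\fs$ its stabilizer in $N_G(M)(k)/M(k)$. The block has a type $(K,\tau)$ with
\[
K=K_M\,G(k)_{x,0+},\qquad K_M=M(k)_x,\qquad K/G(k)_{x,0+}=K_M/M(k)_{x,0+}.
\]
Here $x$ is a point of the extended building of $M$ lying over a vertex, and the building is embedded in that of $G$ so that $\fg_{x,0:0+}=\fm_{x,0:0+}$. The type is a cover of $(K_M,\tau)$. Let $\cH$ be its Hecke algebra.

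\begin{theorem}[{\cite{Mor}, \cite[Theorem~5.3.6]{AFMO1}}]\label{thm:morris}
The double cosets supporting $\cH$ are indexed by a group $\cW=\Omega\ltimes W_\aff$ of affine transformations of $x+\fa_M$, and each of them supports a line. The group $W_\aff$ is an affine Weyl group with walls parallel to root hyperplanes, and $\Omega$ is the stabilizer of an alcove. Moreover
\[
\cH\simeq\CC[\Omega,\mu]\ltimes\cH_\aff,
\]
where $\mu$ is a $2$-cocycle and $\cH_\aff$ is an Iwahori--Hecke algebra of $W_\aff$ with parameters $q_s>1$.
\end{theorem}

Normalize the natural inner product on $\cH$ so that $1$ has norm one, and let $(N_w)_{w\in\cW}$ be an orthonormal basis adapted to the double cosets. We take $N_w=q_w^{-1/2}T_w$ for $w\in W_\aff$. For $\omega\in\Omega$ the element $N_\omega$ is unitary, and $N_\omega N_w$ is a multiple of $N_{\omega w}$. The group $X_*(A)=A(k)/A(k)_0$ is a central subgroup of~$\Omega$.

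\subsection{Positive depth}\label{sec:lift}
Consider tame twisted Levi subgroups $G^0\subsetneq\dots\subsetneq G^d=G$ and unitary characters $\phi_i$ of $G^i(k)$, trivial on $G^i_{\mathrm{sc}}(k)$. For $i<d$ assume that $\phi_i$ is $G^{i+1}$-generic of depth~$r_i$, where $0<r_0<\dots<r_{d-1}$. Let $\fn^i$ be the $G^i$-stable complement of $\fg^i$ in $\fg^{i+1}$. From these data and a depth-zero type $(K^0,\tau^0)$ for $G^0$ at a suitably generic point~$x$, the twisted Kim--Yu construction produces a type $(K,\tau)$ for $G$ with
\begin{equation}\label{eq:KY}
K=K^0G^1(k)_{x,r_0/2}\cdots G^d(k)_{x,r_{d-1}/2},\qquad
\dim\tau=\dim\tau^0\prod_{i<d}|\fn^i_{x,r_i/2:(r_i/2)+}|^{1/2}.
\end{equation}

\begin{theorem}[{\cite{KY}, \cite[\S7]{Fin}, \cite[Theorem~4.4.1]{AFMO2}}]\label{thm:afmo}
Every block of $G(k)$ has a type of this form. The Hecke algebras of $(K,\tau)$ and $(K^0,\tau^0)$ are isomorphic, compatibly with supports and involutions.
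\end{theorem}

The reduction $\pi^0$ of $\pi$ is the representation with the same Hecke module.

On the Galois side, let $\wh\phi\colon W_k\to Z(\wh G^0)$ be a cocycle attached to $\prod_i\phi_i|_{G^0(k)}$. Choose an $L$-embedding ${}^Lj\colon{}^LG^0\to{}^LG$ that extends $\wh G^0\subseteq\wh G$ and is the identity on $P_k$; see \cite[\S5.2]{Kal1}. The \emph{lift} of a tame parameter $\varphi^0$ for $G^0$ is
\[
\varphi={}^Lj\circ(\wh\phi\cdot\varphi^0).
\]
We check in Lemma~\ref{lem:lift} that $S_\varphi^+=S_{\varphi^0}^+$, so enhancements lift as well. The enhanced parameter of $\pi$ is by definition the lift of that of $\pi^0$, with $G^0$ rigidified compatibly with~$G$. This is the construction of \cite{Mis2}. Our arguments apply to every choice of embedding, rigidification, and isomorphism in Theorem~\ref{thm:afmo}.

\subsection{Graded Hecke algebras}\label{sec:graded}
Fix a parabolic subgroup $P$ with Levi factor~$M$, and let $t=(\varphi_t,\epsilon)$ be a bounded, tame, cuspidal enhanced parameter for~$M$. Put
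\[
\cG=\cG_t=\frac{Z_{\wh G^+}(\varphi_t(W_k))}{Z(\wh G^+)^{\Gamma_k,\circ}},\qquad
\TT=\frac{Z(\wh M^+)^{\Gamma_k,\circ}}{Z(\wh G^+)^{\Gamma_k,\circ}},\qquad
\cM=Z_\cG(\TT).
\]
Then $X^*(\TT)$ is a lattice in~$\fa$. The restriction of $\varphi_t$ to $\SL_2$ gives a nilpotent element $v\in\Lie\cM$, and $\epsilon$ is a cuspidal representation of $S_\cM=\pi_0Z_\cM(v)=\pi_0(S_{\varphi_t}^+)$. Let $N$ be the stabilizer of the pair $(\TT,v)$ in~$\cG$. The stabilizer of $t$ in the relative Weyl group is $W_t=N_\epsilon/Z_\cM(v)$.

The parabolic $P$ determines a subgroup $\cM U$ of $\cG$, with $U$ unipotent. For a nilpotent $y\in\Lie\cG$ let
\[
\cP_y=\{g\in\cG/\cM U:\Ad(g^{-1})y\in\Ad(\cM)v+\Lie U\},\qquad S=\pi_0Z_\cG(y).
\]
The representation $\epsilon$ defines a local system on~$\cP_y$. For an irreducible representation $\rho$ of $S$ put
\[
m(y,\rho)=\dim\Hom_S\bigl(\rho,H_*(\cP_y,\epsilon)\bigr).
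\]
A subscript $\circ$ marks the corresponding objects for the connected group~$\cG^\circ$. Thus $S_\circ=\pi_0Z_{\cG^\circ}(y)$, and $\epsilon_\circ$ is a fixed constituent of $\epsilon$ on $S_{\cM,\circ}$.

Building on Lusztig's work, Aubert, Moussaoui, and Solleveld attach to $t$ a twisted graded Hecke algebra $\HH_t$. It is the crossed product of Lusztig's algebra $\HH_{t,\circ}$ for $(\cG^\circ,\cM^\circ,v,\epsilon_\circ)$ with a twisted group algebra of $W_t/W_{t,\circ}$. We need the following facts from \cite[\S5]{AMS1}, \cite[\S\S2--4]{AMS2}, and \cite[Theorem~3.18]{AMS3}.
\begin{enumerate}
\item[(G1)] The roots $\alpha$ and parameters $c_\alpha>0$ of $\HH_{t,\circ}$ depend only on $\Lie\cG$, $\Lie\TT$, and~$v$.
\item[(G2)] The enhanced parameters for $G$ with cuspidal support in $t\exp(\fa^*)$ correspond bijectively to the simple $\HH_t$-modules with weights in~$\fa^*$. Write $E_t(\varphi,\rho)$ for the module. The $c_\alpha$ are scaled so that its central character is the cuspidal support.
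\item[(G3)] If such a $\varphi$ is bounded and discrete, it can be conjugated to agree with $\varphi_t$ on~$W_k$. It is then given by a distinguished nilpotent $y\in\Lie\cG$, with $S=\pi_0(S_\varphi^+)$. The module $E_t(\varphi,\rho)$ is a standard module, up to the Iwahori--Matsumoto involution, and has dimension $m(y,\rho)$.
\item[(G4)] In that case let $\rho_\circ$ be a constituent of $\rho|_{S_\circ}$. The restriction of $E_t(\varphi,\rho)$ to $\HH_{t,\circ}$ is a direct sum of Lusztig's modules $E_\circ(y',\rho')$, where each $(y',\rho')$ is $\cG$-conjugate to $(y,\rho_\circ)$. Lusztig's modules are unchanged by pullback along an isogeny.
\item[(G5)] The $S$-module $H_*(\cP_y,\epsilon)$ is independent of~$U$. It contains $\rho$ exactly when the cuspidal support of $(y,\rho)$ is the conjugacy class of $(\cM,v,\epsilon)$. In the connected case $N$ fixes $\epsilon$, and $W_t=N_\cG(\cM)/\cM$.
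\end{enumerate}

\subsection{Jacquet modules}
Let $\pi$ be irreducible in the depth-zero block~$\fs$, and let $r_P\pi$ be its normalized Jacquet module. The \emph{exponents} of $\pi$ are the composition factors of $r_P\pi$ that lie in~$\cO$. Let $\ell(\pi)$ be their number, counted with multiplicity. For unitary $t\in\cO$ put
\[
\ch_t\pi=\sum_{\nu\in\fa^*}[r_P\pi:t\otimes\exp\nu]\cdot[\nu]\in\mathbb Z[\fa^*],
\]
and let $\ell_t(\pi)$ be the sum of the coefficients.

\begin{definition}\label{def:compat}
A \emph{correspondence for $\fs$} consists of a bijection from $\cO$ to an unramified orbit of tame cuspidal enhanced parameters for~$M$, and a bijection from the irreducible representations in $\fs$ to the enhanced parameters supported on that orbit. It is \emph{compatible with Jacquet modules} if it has the following properties.
\begin{enumerate}
\item The first bijection is equivariant for unramified twists, matches unitary points with bounded ones, and identifies $W_\fs$ and its action with their Galois counterparts.
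\item For unitary $t\in\cO$, a representation $\pi$ has cuspidal support in $t\exp(\fa^*)$ if and only if its parameter $(\varphi,\rho)$ does. In that case $\ch_t\pi$ is the multiset of weights of $E_t(\varphi,\rho)$.
\item Discrete series correspond to bounded discrete parameters.
\end{enumerate}
\end{definition}

In (2), the parabolic $P$ is matched with a positive system for $\HH_t$ so that the two versions of Casselman's criterion agree. This absorbs all sign conventions.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item[(a)] The correspondence of Solleveld and Xu for non-singular depth-zero blocks is compatible with Jacquet modules. On $\cO$ it is an instance of Kaletha's correspondence \cite[Theorems~1--3 and~10.4]{SX}.
\item[(b)] Conjecture~\ref{conj} holds for Kaletha's correspondence \cite{Oha1}.
\item[(c)] For inner forms of unramified groups, Solleveld's bijection between unipotent representations and unramified enhanced parameters is compatible with Jacquet modules \cite{Sol}. It satisfies Conjecture~\ref{conj} \cite{FOS}.
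\end{enumerate}
\end{theorem}

Let us indicate how the cited statements give property~(2). Both correspondences are defined by an equivalence between finite-length representations in $\fs$ and finite-dimensional modules over the affine Hecke algebra of \cite{AMS3}, followed by the parametrization \cite[Theorem~3.18]{AMS3}. The equivalence carries $r_P$ to restriction to the Bernstein subalgebra. The parametrization is defined by requiring that the weight spaces for $t\exp(\fa^*)$ add up to $E_t(\varphi,\rho)$. The choice of $P$ is immaterial, since it enters only through a positive system in the root system of the Hecke algebra, and $W_\fs$ permutes those systems transitively.

Part (b) assumes that $p$ is odd, good, and prime to the orders of $\pi_0$ of the center and $\pi_1$ of the derived group. Our hypothesis on $p$ implies this for every twisted Levi subgroup of~$G$.

\section{Automorphic side}\label{sec:aut}

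\subsection{Formal degree from a type}
Call a simple $\cH_\aff$-module $E$ \emph{square-integrable} if its matrix coefficients $w\mapsto\langle N_wv,v^\vee\rangle$ are square-summable. Such a module is unitary. Writing $\|\cdot\|_E$ for the Hilbert--Schmidt norm, we define
\[
\delta(E)=\dim E\Big/\sum_{w\in W_\aff}\|N_w\|_E^2.
\]
This is the formal degree of $E$ divided by its dimension. It is invariant under diagram automorphisms that preserve the parameters.

By Clifford theory, a simple $\cH$-module $V$ restricts to a direct sum of $\Omega$-conjugate simple $\cH_\aff$-modules. If they are square-integrable then they share one value of~$\delta$. We denote it by $\delta(V)$, or by $\delta(\pi)$ when $V$ is the module of~$\pi$. The next lemma is a form of the Plancherel formula for types \cite{BHK}. It applies in any depth, by Theorem~\ref{thm:afmo}.

\begin{lemma}\label{lem:type}
Let $\pi$ be an irreducible representation containing $(K,\tau)$ on which $A(k)$ acts unitarily, and let $V$ be its Hecke module. Then $\pi$ is a discrete series if and only if the matrix coefficients of $V$ are square-summable on $\cW/X_*(A)$. In that case $\Omega/X_*(A)$ is finite and
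\[
\deg\pi=\frac{\dim\tau}{\vol K}\cdot\frac{\delta(V)\dim V}{|\Omega/X_*(A)|}.
\]
\end{lemma}

\begin{proof}
Let $e_\tau$ be the idempotent of~$\tau$. We have $e_\tau C_c^\infty(G(k))e_\tau\simeq\cH\otimes\operatorname{End}(\tau)$ and $e_\tau\pi\simeq V\otimes\tau$ \cite[\S2]{BK}. Choose a Haar measure on $G(k)$ giving $K$ the volume $\vol K$. If $E_{ij}$ are the matrix units of $\operatorname{End}(\tau)$, the functions $N_w\otimes E_{ij}$ are orthogonal, each of squared norm $\dim\tau/\vol K$. Apply Parseval's identity on each double coset and sum modulo $A(k)$. For any Hermitian norm on $V$ this gives
\[
\int_{G(k)/A(k)}\|e_\tau\pi(g)e_\tau\|^2\,dg=\vol K\cdot\dim\tau\sum_{w\in\cW/X_*(A)}\|N_w\|_V^2,
\]
which proves the criterion.

Now let $\pi$ be a discrete series and use an invariant norm. By Schur orthogonality the integral is $(\dim\tau\dim V)^2/\deg\pi$. Since each $N_\omega$ is unitary, $\|N_{\omega w}\|_V=\|N_w\|_V$. Therefore $\Omega/X_*(A)$ is finite and the sum equals $|\Omega/X_*(A)|\dim V/\delta(V)$.
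\end{proof}

\subsection{Reduction to depth zero}
\begin{proof}[Proof of Theorem~\ref{thmA}]
The lattice $X_*(A_{G^0})$ lies in $\Omega$, so Lemma~\ref{lem:type} forces $A_{G^0}=A$. The same lemma then shows that $\pi^0$ is a discrete series and that
\[
\frac{\deg\pi}{\deg\pi^0}=\frac{\dim\tau}{\dim\tau^0}\cdot\frac{\vol K^0}{\vol K}.
\]
By \eqref{eq:KY} and the Moy--Prasad isomorphism \cite[\S3.5]{Sch},
\[
[K:G(k)_{x,0+}]=[K^0:G^0(k)_{x,0+}]\prod_{i<d}|\fn^i_{x,0+:r_i/2}|^{-1}.
\]
Combining this with \eqref{eq:vol} and \eqref{eq:KY}, we find that $\log_q(\deg\pi/\deg\pi^0)$ is the sum over $i<d$ of
\[
\tfrac12\dim\fn^i+\Bigl(\tfrac12\len\fn^i_{x,0:0+}+\len\fn^i_{x,0+:r_i/2}+\tfrac12\len\fn^i_{x,r_i/2:(r_i/2)+}\Bigr).
\]
Choose a tame maximal torus of $G^0$ whose apartment contains~$x$. Schwein's length theorem \cite[\S3.6]{Sch} says that the bracket equals $\frac12r_i\dim\fn^i$, provided that $r_i$ lies in the value group of the field of definition of each root in~$\fn^i$. Genericity of $\phi_i$ guarantees this \cite[\S2.1]{Sch}, and neither statement needs the torus to be elliptic. Finally, $\dim\fn^i=|R_{i+1}|-|R_i|$.
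\end{proof}

In particular, the reduction of a discrete series always has $A_{G^0}=A$.

\subsection{Bernstein presentation}\label{sec:bern}
For the rest of this section $\fs$ is a depth-zero block containing a discrete series. Let $\Lambda\subset\fa_M$ and $Q\subset\fa$ be the groups of translations in $\cW$ and $W_\aff$. By Lemma~\ref{lem:type}, $Q$ spans~$\fa$.

Two adjacent parallel walls with reflections $s,s'$ give a translation $\alpha=ss'$. These translations form a reduced root system $\Sigma$ that generates~$Q$, and $W_\aff=Q\rtimes W(\Sigma)$. Ordering $s,s'$ so that $q_s\geq q_{s'}$, put
\[
q_\alpha=(q_sq_{s'})^{1/2},\qquad q_{\alpha*}=(q_s/q_{s'})^{1/2},\qquad\text{so that}\quad q_\alpha>q_{\alpha*}\geq1.
\]
The parabolic $P$ singles out a positive system~$\Sigma^+$. The elements $N_\lambda$, for dominant $\lambda\in\Lambda$, extend multiplicatively up to scalars to Bernstein elements $\theta_\lambda$, $\lambda\in\Lambda$. Different positive systems give conjugate families. We call $(\Sigma,\Sigma^+,q_\alpha,q_{\alpha*})$ the \emph{Bernstein data} of~$\fs$. By the Bernstein presentation \cite[\S3]{Lus}, they determine $\cH_\aff$ together with the elements $\theta_\lambda$ for $\lambda\in Q$, up to an inner automorphism.

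The Hecke algebra $\cH_M$ of $(K_M,\tau)$ is a twisted group algebra of~$\Lambda$. Its center is $\CC[X]$ for a sublattice $X$ of finite index, and its simple modules all have the same dimension~$e$. They are parametrized by $\cO\simeq\Hom(X,\CC^\times)$.

The embedding $\cH_M\to\cH$ that corresponds to $r_P$ preserves supports on $P$-positive elements \cite[\S\S7--8]{BK}. The factor that normalizes $r_P$ makes it isometric on them. So its image is the span of the~$\theta_\lambda$, and the module $V$ of $\pi$ satisfies
\begin{equation}\label{eq:dimV}
\dim V=e\,\ell(\pi).
\end{equation}
Since $\cH$ is free of rank $[\cW:\Lambda]$ over $\cH_M$, comparing \eqref{eq:dimV} for an induced representation with the geometric lemma gives $[\cW:\Lambda]=|W_\fs|$.

The cocycle of $\cH$ is inflated from $\cW/W_\aff$, so $Q\subseteq X$. Thus each $\theta_\lambda$ with $\lambda\in Q$ is a function on~$\cO$, of absolute value one at unitary points. The cocycle is symmetric on~$X$, so $\cH_\aff$ and $\CC[X]$ generate an untwisted extended affine Hecke algebra $\cH(X)=\cH_\aff\rtimes X/Q$.

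\subsection{Degree computation}
\begin{lemma}\label{lem:ratio}
For a discrete series $\pi$ in $\fs$ and any unitary $\sigma\in\cO$,
\[
\frac{\deg\pi}{\deg\sigma}=\frac{q^{(\dim G-\dim M)/2}}{(1-q^{-1})^{\dim\fa}}\cdot\frac{\ell(\pi)}{|W_\fs|}\cdot[Q:X_*(A_M/A)]\cdot|W(\Sigma)|\,\delta(\pi).
\]
\end{lemma}

\begin{proof}
We have $|\Omega/X_*(A)|=[\Lambda:Q\oplus X_*(A)]\cdot|W_\fs|/|W(\Sigma)|$. Lemma~\ref{lem:type}, applied to $G$ and to~$M$, and \eqref{eq:dimV} give
\[
\deg\pi=\frac{\dim\tau}{\vol K}\cdot\frac{e\,\ell(\pi)\,|W(\Sigma)|\,\delta(\pi)}{|W_\fs|\,[\Lambda:Q\oplus X_*(A)]},\qquad
\deg\sigma=\frac{\dim\tau}{\vol K_M}\cdot\frac{e}{[\Lambda:X_*(A_M)]}.
\]
Here $\vol K_M$ is computed in $M(k)/A_M(k)$. In the quotient, $e$ cancels and the two indices combine to $[Q\oplus X_*(A):X_*(A_M)]=[Q:X_*(A_M/A)]$. By \eqref{eq:vol} and the description of $K$ in Section~\ref{sec:types}, $\vol K_M/\vol K$ is the first factor in the statement.
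\end{proof}

\subsection{Exponents}
We next show that $\delta(\pi)$ can be recovered from the exponents of $\pi$ over a single unitary point. The key input is due to Evens and Mirkovi\'c \cite{EM} for equal parameters and to Barbasch and Ciubotaru \cite{BC} in general; see also \cite{Mac}. It says that \emph{the weight multisets of the simple modules of a graded Hecke algebra with nonzero parameters are linearly independent}.

\begin{lemma}\label{lem:linear}
Fix Bernstein data and a unitary character $u$ of~$Q$. There is a linear form $D_u$ on $\RR[\fa^*]$, depending on nothing else, with the following property. If $\pi$ is a discrete series in any depth-zero block with these data, and $t\in\cO$ is unitary with $t|_Q=u$, then
\[
D_u(\ch_t\pi)=\delta(\pi)\,\ell_t(\pi).
\]
\end{lemma}

\begin{proof}
Let $\Sigma_1=\{\alpha:q_{\alpha*}=1\}\cup\{2\alpha:q_{\alpha*}\neq1\}$, and let $Y\subset\fa$ be the weight lattice of this root system. Equivalently, $Y$ consists of all the translations of $\fa$ that preserve the walls and their parameters. Form $\cH(Y)=\cH_\aff\rtimes Y/Q$, and extend $u$ to a unitary character $\tilde u$ of~$Y$. For an $\cH(Y)$-module $E$, let $E_{\tilde u}$ be the sum of the generalized weight spaces for $\tilde u\exp(\fa^*)$, and let $\ch_{\tilde u}E\in\mathbb Z[\fa^*]$ record their dimensions.

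Because $Y$ is the weight lattice, the stabilizer of $\tilde u$ in $W(\Sigma)$ is generated by the reflections in the roots of $\Sigma_1$ killed by~$\tilde u$ \cite{St}. Lusztig's reduction theorems (\cite[\S\S8--9]{Lus}, \cite[\S2]{OS}) therefore identify the simple modules $E$ such that $E_{\tilde u}\neq0$ with the simple modules with real weights of a graded Hecke algebra. The identification is $E\mapsto E_{\tilde u}$. The parameters of the graded algebra are positive multiples of $\log q_\alpha$, or of $\log q_{\alpha*}$ when $u(\alpha)=-1$ and $q_{\alpha*}\neq1$, so none is zero.

Hence the nonzero $\ch_{\tilde u}E$, for $E$ simple, are linearly independent. We may choose $D_u$ so that
\begin{equation}\label{eq:D}
D_u(\ch_{\tilde u}E)=\delta(E)\dim E_{\tilde u}
\end{equation}
for every simple $E$ whose restriction to $\cH_\aff$ is square-integrable. Twisting by characters of $Y/Q$ permutes the extensions $\tilde u$ transitively and does not affect restrictions to $\cH_\aff$. So \eqref{eq:D} holds for every extension.

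Now let $V$ be the module of~$\pi$. Translations in $X$ preserve the walls and their parameters, so $X\subseteq Y\oplus L$, where $L$ is the projection of $X$ to~$\fa_G$. Extend $t$ to a unitary character $(\tilde u,l)$ of $Y\oplus L$. Let $E$ be the $l$-eigenspace of the central lattice $L$ in
\[
\cH(Y\oplus L)\otimes_{\cH(X)}V=\CC[Y\oplus L]\otimes_{\CC[X]}V.
\]
The right-hand description shows that $\ch_{\tilde u}E=e\ch_t\pi$. The left-hand description shows that every $\cH_\aff$-constituent of $E$ is a twist of a constituent of $V$ by a diagram automorphism preserving the parameters. Thus every composition factor of $E$ has $\delta=\delta(\pi)$. Summing \eqref{eq:D} over these factors and dividing by $e$ proves the lemma.
\end{proof}

\section{Galois side}\label{sec:gal}

\subsection{Lifting}
We begin with the Galois counterpart of Theorem~\ref{thmA}, in the notation of Section~\ref{sec:lift}. The equality of centralizers is also part of the reduction in \cite{Mis2}.

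\begin{lemma}\label{lem:lift}
Let $\varphi$ be the lift of a tame parameter~$\varphi^0$. Then $S_\varphi^+=S_{\varphi^0}^+$. If $A_{G^0}=A$ and $\varphi^0$ is discrete, then $\varphi$ is discrete and
\[
\Delta(\varphi,\rho)=\Delta(\varphi^0,\rho)\cdot\exp_q\Bigl(\tfrac12\sum_{i=0}^{d-1}(1+r_i)(|R_{i+1}|-|R_i|)\Bigr).
\]
\end{lemma}

\begin{proof}
Choose a maximal torus of $G^0$ with tame splitting field~$k'$, and let $\alpha\in R_{i+1}\setminus R_i$. Wild inertia acts through $\varphi$ on the root line of $\alpha^\vee$ by $\alpha^\vee\circ\wh\phi$. Under class field theory for $k'$, this character corresponds to $\prod_j\phi_j\circ N_{k'/k}\circ\alpha^\vee$.

The factors with $j>i$ are trivial, because $\alpha^\vee$ lifts to $G^j_{\mathrm{sc}}$. The factors with $j<i$ have depth less than~$r_i$. The factor with $j=i$ has depth $r_i$ by genericity \cite[Lemma~3.6.8]{Kal1}. These depths are measured with the valuation of~$k$, and $k'/k$ is tame. So $P_k$ acts on the root line nontrivially, with break~$r_i$.

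It follows that the centralizer of $\wh\phi(P_k)$ in $\wh G$ has identity component~$\wh G^0$. This centralizer is connected. Indeed, the centralizer of a semisimple element of $p$-power order has a component group that is both a $p$-group and a subquotient of the Weyl group \cite{St}, and we apply this to the generators of $\wh\phi(P_k)$ in turn. Thus $S_\varphi\subseteq\wh G^0$. As $\wh\phi$ is central in $\wh G^0$, we get $S_\varphi=S_{\varphi^0}$.

If $A_{G^0}=A$, it follows that $\varphi$ is discrete when $\varphi^0$ is, and that $S_\varphi^\natural=S_{\varphi^0}^\natural$. The adjoint representation of $\varphi$ is the direct sum of that of $\varphi^0$ and the self-dual representations $\wh\fg^{i+1}/\wh\fg^i$. Now apply \eqref{eq:gamma}.
\end{proof}

\subsection{Component groups}
For the rest of this section $(\varphi,\rho)$ is a tame, bounded, discrete parameter, given as in (G3) by $t=(\varphi_t,\epsilon)$ and a pair $(y,\rho)$. Put
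\[
\kappa=\frac{|W_t|}{m(y,\rho)}\cdot\frac{\dim\rho}{|S|}\cdot\frac{|S_\cM|}{\dim\epsilon},\qquad
\Xi=q^{-(\dim G-\dim M)/2}\,\frac{|\gamma(0,\varphi,\Ad,\psi)|}{|\gamma(0,\varphi_t,\Ad,\psi)|},
\]
where the factor for $\varphi_t$ is computed in~$M$.

\begin{lemma}\label{lem:galratio}
$\displaystyle\frac{\Delta(\varphi,\rho)}{\Delta(\varphi_t,\epsilon)}=q^{(\dim G-\dim M)/2}\cdot\frac{m(y,\rho)}{|W_t|}\cdot[X^*(\TT):X_*(A_M/A)]\cdot\kappa\,\Xi.$
\end{lemma}

\begin{proof}
Let $z$ be the degree of $\wh G^+\to\wh G$, and put $\TT_G=Z(\wh G^+)^{\Gamma_k,\circ}$ and $\TT_M=Z(\wh M^+)^{\Gamma_k,\circ}$. The kernel of $S_\varphi^+\to\wh A$ has order $z|S_\varphi^\natural|$. The identity component of $S_\varphi^+$ is $\TT_G$, which is isogenous to~$\wh A$. Hence
\[
z|S_\varphi^\natural|=|S|\cdot[X^*(\TT_G):X_*(A)],\qquad\text{and likewise}\qquad
z|S_{\varphi_t}^\natural|=|S_\cM|\cdot[X^*(\TT_M):X_*(A_M)].
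\]
Compare covolumes in $\fa_M=\fa\oplus\fa_G$, using the exact sequences
\begin{gather*}
0\to X^*(\TT)\to X^*(\TT_M)\to X^*(\TT_G)\to0,\\
0\to X_*(A)\to X_*(A_M)\to X_*(A_M/A)\to0.
\end{gather*}
This gives $|S_{\varphi_t}^\natural|/|S_\varphi^\natural|=[X^*(\TT):X_*(A_M/A)]\cdot|S_\cM|/|S|$, and the lemma follows.
\end{proof}

Each factor of $\kappa$ is sensitive to the components of $\cG$, but their product is not.

\begin{lemma}\label{lem:kappa}
Let $\kappa_\circ$ be defined like $\kappa$, for the group $\cG^\circ$ and any $\cG$-conjugate of $(y,\rho_\circ)$. Then $\kappa=\kappa_\circ$.
\end{lemma}

\begin{proof}
Both numbers are invariant under conjugation by~$\cG$. So we may assume that $(y,\rho_\circ)$ has cuspidal support $(\cM^\circ,v,\epsilon_\circ)$. Consider
\[
\widetilde\cP=\{g\in\cG/Z_\cM(v)^\circ U:\Ad(g^{-1})y\in v+\Lie U\},
\]
a principal $S_\cM$-bundle over~$\cP_y$. Let $B$ be the part of $H_*(\widetilde\cP)$ on which $S_\cM$ acts through cuspidal representations. We compute $b=\dim\Hom_S(\rho,B)$ in two ways.

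First, $B$ is the sum over cuspidal $\epsilon'$ of $\dim\epsilon'$ copies of $H_*(\cP_y,\epsilon')$. By (G5), $\rho$ occurs only for $\epsilon'$ in the $N$-orbit of~$\epsilon$, and always with the same multiplicity. Thus
\[
b=[N:N_\epsilon]\cdot\dim\epsilon\cdot m(y,\rho).
\]

Second, $\widetilde\cP$ is a disjoint union of pieces indexed by the cosets $c\in\cG/\cG^\circ$. Cuspidality is detected on $S_{\cM,\circ}$, which preserves each piece, so $B=\bigoplus_cB_c$. The group $S/S_\circ$ permutes the cosets freely. The restriction $\rho|_{S_\circ}$ is a sum of $\dim\rho/\dim\rho_\circ$ conjugates of~$\rho_\circ$. By Frobenius reciprocity,
\[
b=\frac{|S_\circ|}{|S|}\cdot\frac{\dim\rho}{\dim\rho_\circ}\sum_c\dim\Hom_{S_\circ}(\rho_\circ,B_c).
\]
Translation by $g^{-1}$ identifies the piece indexed by $c=g\cG^\circ$ with the analogue of $\widetilde\cP$ for $\cG^\circ$ and $\Ad(g^{-1})y$. By (G5) for $\cG^\circ$, the term indexed by $c$ vanishes unless $g^{-1}$ preserves the $\cG^\circ$-class of $(\cM^\circ,v)$, that is, unless $c$ meets~$N$. In that case it equals $\dim\epsilon_\circ\cdot m_\circ(y,\rho_\circ)$. There are $[N:N\cap\cG^\circ]$ such cosets.

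The groups $N$, $N_\epsilon$, and $N\cap\cG^\circ$ have the same identity component, and
\[
|\pi_0(N_\epsilon)|=|W_t|\,|S_\cM|,\qquad|\pi_0(N\cap\cG^\circ)|=|W_{t,\circ}|\,|S_{\cM,\circ}|.
\]
Equating the two values of $b/|\pi_0(N)|$ gives
\[
\frac{\dim\epsilon\cdot m(y,\rho)}{|W_t|\,|S_\cM|}=\frac{|S_\circ|\dim\rho}{|S|\dim\rho_\circ}\cdot\frac{\dim\epsilon_\circ\cdot m_\circ(y,\rho_\circ)}{|W_{t,\circ}|\,|S_{\cM,\circ}|},
\]
which is the assertion.
\end{proof}

\subsection{The unramified group}\label{sec:H}
Write the reductive Lie algebra $\wh\fg^{\varphi(I_k)}$ as $\wh\fh\oplus\fc$, with $\wh\fh$ semisimple and $\fc$ central. Since $\varphi$ is discrete, $\fc^{\Frob}=\Lie Z(\wh G)^{\Gamma_k}$. Let $\wh H$ be the simply connected group with Lie algebra~$\wh\fh$. It maps to $\wh G^+$, and $\varphi(\Frob)$ acts on it by a semisimple automorphism.

The fixed-point group $\cG_H$ of this automorphism is connected \cite{St}. The map $\cG_H\to\cG^\circ$ is an isogeny, since both groups have Lie algebra $\wh\fh^{\Frob}$. Let $\TT_H\subseteq\cG_H$ be the torus covering $\TT$, and put $n=[X^*(\TT_H):X^*(\TT)]$.

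The Levi subgroup $\wh M_H=Z_{\wh H}(\TT_H)$ and the parabolic subgroup determined by $P$ are stable under $\varphi(\Frob)$. Choose a pinning of $\wh H$ for which they are standard. Then $\varphi(\Frob)$ acts as $\Ad(h)\circ\vartheta$, with $\vartheta$ pinned and $h\in\wh M_H$. The pair $(\wh H,\vartheta)$ is dual to an unramified adjoint $k$-group~$H$, with Levi subgroup~$M_H$. Because $\varphi_t$ is discrete for $M$, we have $Z(\wh M_H)^{\vartheta,\circ}=\TT_H$.

Let $(y',\rho')$ be one of the pairs in (G4). Define an unramified parameter $\varphi_H$ for $H$ by $\Frob\mapsto h\vartheta$ and the nilpotent element~$y'$, and let $\rho_H$ be the pullback of~$\rho'$. This parameter is bounded and discrete. Its cuspidal support lies over the point $t_H$ defined for $M_H$ by $h\vartheta$, $v$, and the pullback of~$\epsilon_\circ$. The group attached to $t_H$ in Section~\ref{sec:graded} is~$\cG_H$, so
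\begin{equation}\label{eq:sameE}
E_{t_H}(\varphi_H,\rho_H)=E_\circ(y',\rho').
\end{equation}
Let $\kappa_H$ and $\Xi_H$ be the invariants of $(\varphi_H,\rho_H)$.

\begin{lemma}\label{lem:H}
We have $\kappa_H=\kappa/n$ and $\Xi_H=\Xi$.
\end{lemma}

\begin{proof}
Let $C$ be the kernel of $\cG_H\to\cG^\circ$. Passing from $\cG^\circ$ to $\cG_H$ does not change the Weyl group, the multiplicity $m$, or the dimensions of the two enhancements. The reductive centralizer of $y'$ is finite, so $|S_\circ|$ is multiplied by~$|C|$. The reductive centralizer of $v$ in the Levi subgroup has identity component $\TT_H$, so $|S_{\cM,\circ}|$ is multiplied by $|C|/|C\cap\TT_H|=|C|/n$. Hence $\kappa_H=\kappa_\circ/n$, and Lemma~\ref{lem:kappa} gives the first claim.

For the second claim we may conjugate $\varphi$ by $\cG$ and assume that $y=y'$. The adjoint representations of $\varphi$ and $\varphi_t$ are
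\[
\wh\fh\oplus\fc/\fc^{\Frob}\oplus\wh\fg'\qquad\text{and}\qquad(\wh\fm_H/\Lie\TT_H)\oplus\fc/\fc^{\Frob}\oplus\wh\fm',
\]
where $\wh\fg'$ and $\wh\fm'$ are the complements of the inertia invariants. The first summands give the adjoint $\gamma$-factors of $\varphi_H$ and of~$t_H$. The second summands have the same finite, nonzero $\gamma$-factor. The third summands are tame and self-dual, and
\[
\dim\wh\fg'-\dim\wh\fm'=(\dim G-\dim M)-(\dim H-\dim M_H).
\]
So \eqref{eq:gamma} with $r=0$ gives $\Xi=\Xi_H$.
\end{proof}

\section{Comparison}\label{sec:com}

Let $\fs$ be a depth-zero block with a correspondence compatible with Jacquet modules. Let $\pi$ be a discrete series in $\fs$ with parameter $(\varphi,\rho)$, and let $t$ be the unitary part of one of its exponents.

The unitary parts of the exponents lie in the orbit $W_\fs t$, which has $|W_\fs|/|W_t|$ elements. By Definition~\ref{def:compat}, (G3), and (G5), each element of the orbit occurs $m(y,\rho)$ times. Thus $\ell(\pi)/|W_\fs|=m(y,\rho)/|W_t|$. Dividing Lemma~\ref{lem:ratio} by Lemma~\ref{lem:galratio}, we obtain
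\begin{equation}\label{eq:key}
\frac{\deg\pi/\Delta(\varphi,\rho)}{\deg t/\Delta(\varphi_t,\epsilon)}=\frac{\delta(\pi)}{\delta^\vee},\qquad
\text{where}\quad\delta^\vee=\frac{(1-q^{-1})^{\dim\fa}\,\kappa\,\Xi}{|W(\Sigma)|\,[Q:X^*(\TT)]}.
\end{equation}
We must show that $\delta(\pi)=\delta^\vee$.

For a pair $(y',\rho')$ in (G4), Theorem~\ref{thm:known}(c) attaches to $(\varphi_H,\rho_H)$ a unipotent discrete series $\pi_H$ of an inner form of~$H$. Let $\fs_H$ be its block and $\cO_H\ni t_H$ its cuspidal orbit. We identify the spaces $\fa$ for $G$ and $H$ by means of the isogeny $\TT_H\to\TT$.

\begin{lemma}\label{lem:data}
The blocks $\fs$ and $\fs_H$ have the same Bernstein data, and $t|_Q=t_H|_Q$.
\end{lemma}

\begin{proof}
Let $\cZ\subset\cO$ be the union, over $\alpha\in\Sigma$, of the hypersurfaces $\theta_\alpha=q_\alpha$ and, when $q_{\alpha*}\neq1$, the hypersurfaces $\theta_\alpha=-q_{\alpha*}$. Define $\cZ_H\subset\cO_H$ in the same way. We first show that $\cZ$ and $\cZ_H$ have the same preimage in $\TT_H$ under the maps $z\mapsto zt$ and $z\mapsto zt_H$.

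Let $t'\in\cO$ be unitary, and let $\nu\in\fa^*$ have trivial stabilizer in~$W_{t'}$. The $\cH$-module induced from $t'\exp\nu$ is multiplicity-free. It is therefore simple exactly when all the rank-one intertwining operators are invertible. The operators that do not belong to roots of $\Sigma$ come from invertible elements of $\cH$, and those that do fail to be invertible exactly on~$\cZ$. This is Kato's criterion \cite{Kat}. So more than one irreducible representation has support $t'\exp\nu$ if and only if $t'\exp\nu\in\cZ$.

The same criterion for $\HH_{t'}$ says that more than one simple module has central character $W_{t'}\nu$ if and only if $\alpha(\nu)=c_\alpha$ for some root $\alpha$ of $\HH_{t',\circ}$. By Definition~\ref{def:compat}(2) and (G2), the two counts agree. Both loci in $\fa^*$ are finite unions of affine hyperplanes missing the origin, and the points with trivial stabilizer are dense in each such hyperplane. Therefore
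\[
\{\nu\in\fa^*:t'\exp\nu\in\cZ\}=\bigcup_\alpha\{\nu:\alpha(\nu)=c_\alpha\}.
\]
The same holds for~$H$. For unitary $z\in\TT_H$, the groups $\cG_{zt}$ and $\cG_{zt_H}$ have the same Lie algebra, namely the fixed points of $\Ad(zh)\vartheta$ on~$\wh\fh$. By (G1) they give the same hyperplanes. Every element of $\TT_H$ has the form $z\exp\nu$, so the two preimages coincide.

It remains to recover the data from the common preimage. The directions of its components are the root hyperplanes of~$\Sigma$. Fix one direction, and let $\alpha$ be the root with that direction that is positive for~$P$, viewed as a character of~$\TT_H$. Since $q_\alpha>q_{\alpha*}$, the components in that direction on which $|\alpha|$ is largest make up the set
\[
\{z\in\TT_H:\alpha(z)\,\theta_\alpha(t)=q_\alpha\}.
\]
This set is a coset of $\ker\alpha$, so it determines $\alpha$ and the number $q_\alpha/\theta_\alpha(t)$. As $|\theta_\alpha(t)|=1$, it determines both $q_\alpha$ and $\theta_\alpha(t)$. The remaining components in that direction determine $q_{\alpha*}$. The same recipe applies to $\fs_H$, and $\Sigma$ generates~$Q$.
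\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Theorem~\ref{thmA} and Lemma~\ref{lem:lift}, the quotient $\deg\pi/\Delta(\varphi,\rho)$ does not change when $\pi$ is replaced by~$\pi^0$. So we may assume that $\pi$ has depth zero, and by \eqref{eq:key} it suffices to show that $\delta(\pi)=\delta^\vee$.

Write the restriction of $E_t(\varphi,\rho)$ to $\HH_{t,\circ}$ as $\bigoplus_jE_\circ(y_j,\rho_j)$. Let $\pi_j$ be the unipotent discrete series attached above to $(y_j,\rho_j)$. By \eqref{eq:sameE} and compatibility with Jacquet modules for both $G$ and~$H$,
\begin{equation}\label{eq:chsum}
\ch_t\pi=\sum_j\ch_{t_H}\pi_j,\qquad\ell_t(\pi)=\sum_j\ell_{t_H}(\pi_j).
\end{equation}

By Theorem~\ref{thm:known}(c), Conjecture~\ref{conj} holds for $\pi_j$ and for its supercuspidal support. So \eqref{eq:key}, applied to $\pi_j$, gives
\[
\delta(\pi_j)=\frac{(1-q^{-1})^{\dim\fa}\,\kappa_H\,\Xi_H}{|W(\Sigma)|\,[Q:X^*(\TT_H)]}.
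\]
Here $Q$ and $\Sigma$ are those of $\fs$, by Lemma~\ref{lem:data}. We have $[Q:X^*(\TT_H)]=[Q:X^*(\TT)]/n$, so Lemma~\ref{lem:H} shows that $\delta(\pi_j)=\delta^\vee$ for every~$j$.

By Lemma~\ref{lem:data} again, one linear form $D_u$ from Lemma~\ref{lem:linear} serves for $(\pi,t)$ and for all the pairs $(\pi_j,t_H)$. Applying it to \eqref{eq:chsum} gives
\[
\delta(\pi)\,\ell_t(\pi)=\sum_j\delta(\pi_j)\,\ell_{t_H}(\pi_j)=\delta^\vee\,\ell_t(\pi).
\]
Since $\ell_t(\pi)\neq0$, we conclude that $\delta(\pi)=\delta^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $\pi$ has non-singular support, then Theorem~\ref{thm:known}(a) shows that Theorem~\ref{thmC} applies. The right-hand side of its conclusion is $1$ by Theorem~\ref{thm:known}(b).
\end{proof}

\end{document}
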